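# A microscopic derivation of the $\Phi^4_3$ phase transition from the dilute Bose gas in polynomially large boxes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional dilute Bose gas near its critical temperature, for a fixed repulsive potential which may have a hard core. Let $a$ be the scattering length in thermal units. In boxes of side $a^{-\gamma}$, with $\gamma>1$ arbitrary, we show that the density and the condensate density are given by the complex $\Phi^4_3$ measure, with errors that are a fixed power of $a$. On all these scales, condensation therefore sets in at the critical point of $\Phi^4_3$, as predicted by Baym, Blaizot, Holzmann, Laloë and Vautherin. We do not treat the infinite-volume limit at fixed $a$.

The proof replaces the gas, to all orders in $a$, by a classical field. A nonlinear change of variables then makes this field a ferromagnet, and Ginibre's inequality takes over on the scales where perturbation theory fails.

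## 1. Introduction

### 1.1. Setup of problem

The Gibbs measure of the defocusing cubic Schrödinger equation in three dimensions is formally
$$
\exp\Big(-\int \big(|\nabla\phi|^2+\tfrac12|\phi|^4-t|\phi|^2\big)\Big)\,d\phi. \tag{1.1}
$$
After renormalisation, it is the complex $\Phi^4_3$ measure.

The derivation of nonlinear Gibbs measures from quantum Gibbs states began with Lewin, Nam and Rougerie [18] and Fröhlich, Knowles, Schlein and Sohinger [11]. Sohinger [28] reached nonlocal potentials in $L^p$, $p>3$, for a modified state, and proposed going on to more singular interactions. The unmodified state was treated in [12, 19]. Nam, Zhu and Zhu [23] obtained $\Phi^4_3$ on a fixed torus, and Liang [20] improved their result. In both works, the range of the potential is much larger than the distance between particles.

The physical interest of (1.1) is that it should locate Bose–Einstein condensation. Baym, Blaizot, Holzmann, Laloë and Vautherin [3] argued that a dilute gas of density $\rho$ and scattering length $a$ condenses when (1.1) acquires long-range order. This leads to
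$$
T_c=T_0\big(1+(c_*+o(1))\,a\rho^{1/3}\big), \tag{1.2}
$$
where $T_0$ is the critical temperature of the ideal gas and $c_*$ is determined by critical $\Phi^4_3$. Simulations give $c_*\approx1.3$ [1, 16].

Rigorous results have been far from this precision. Condensation is excluded above $T_0(1+C\sqrt{a\rho^{1/3}})$ [22, 27]. It is known in the Gross–Pitaevskii limit, with the ideal critical temperature to leading order [8], and in the ground state on somewhat longer scales [10]. The preprint [24] proves it for hard spheres in infinite volume at some positive temperature. The free energy bound of [4] does not resolve the window (1.2).

In thermal units, a fixed torus for (1.1) is a box of side comparable to $1/a$, in which there is no sharp transition. Our goal is to compare the gas with (1.1) in boxes whose side is any power of $1/a$.

*Notation and conventions.* The small parameter is $g$. We argue along an arbitrary sequence of parameter values with $g\to0$, so the resulting estimates are uniform. We write $X\prec Y$ or $X=O_\prec(Y)$ if $|X|\le C_\varepsilon g^{-\varepsilon}Y$ for every $\varepsilon>0$. A quantity is *slow* if it is $\prec1$, and *negligible* if it is $O(g^N)$ for every $N$. The supremum norm is $\|\cdot\|$, the spatial average of a field is $\hat\phi_0$, and $e_p(x)=e^{ip\cdot x}$.

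### 1.2. The classical system and Gibbs measures

Let $\mathcal L\ge1$ and let $n$ be even. On the lattice of $n^3$ points in the torus of side $\mathcal L$, consider the probability measure with action
$$
\Big(\frac{\mathcal L}{n}\Big)^3\sum_x\Big(|\nabla\phi_x|^2+\frac12|\phi_x|^4+\Big(-2G_n+\frac1{8\pi^2}\log\frac n{\mathcal L}-t\Big)|\phi_x|^2\Big). \tag{1.3}
$$
Here $G_n$ is the diagonal value of the lattice Green function with the constant mode removed. Define
$$
\sigma_n(t,\mathcal L)=\mathbb E|\hat\phi_0|^2,\qquad r_n(t,\mathcal L)=\mathbb E|\phi_x|^2-G_n,\qquad \mathfrak p_n(t,\mathcal L)=\int_0^t r_n(t',\mathcal L)\,dt'.
$$
Let $\sigma(t,\mathcal L)$ and $r(t,\mathcal L)$ be the lower limits as $n\to\infty$. The order parameters and the critical point of $\Phi^4_3$ are
$$
\sigma_-(t)=\liminf_{\mathcal L\to\infty}\sigma(t,\mathcal L),\qquad \sigma_+(t)=\limsup_{\mathcal L\to\infty}\sigma(t,\mathcal L),\qquad t_c=\inf\{t:\sigma_-(t)>0\}.
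$$

We use two classical results.

*Ginibre's inequality* [14]. Write $\phi_x=|\phi_x|e^{i\theta_x}$. Let $\mathcal K$ be the cone generated by the functions $\prod_xf_x(|\phi_x|)\cos(\sum_x n_x\theta_x)$, where $n_x\in\mathbb Z$ and the $f_x$ are nonnegative and nondecreasing. Under a product of rotation-invariant measures weighted by $e^K$, with $K\in\mathcal K$, any two elements of $\mathcal K$ have nonnegative covariance. In particular, $\sigma_n$ and $r_n$ increase with $t$.

*Gaussian domination* [13]. If $G$ is the lattice Green function and $h$ has mean zero, then $\mathbb E\,e^{2\operatorname{Re}\langle h,\phi\rangle}\le e^{\langle h,Gh\rangle}$ under (1.3). In particular, $r_n\le\sigma_n$.

**Proposition 1.1.**

1. For each $\mathcal L$, the sequences $\sigma_n$ and $r_n$ converge outside a countable set of $t$.
2. The limit $\mathfrak p(t)=\lim_{\mathcal L\to\infty}\lim_{n\to\infty}\mathfrak p_n(t,\mathcal L)$ exists and is finite and convex.
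3. We have $t_c<\infty$, and $\mathfrak p$ is nonincreasing on $(-\infty,t_c)$.

The proof is given in Section 5.

### 1.3. The quantum system and Gibbs states

**Definition 1.2.** A potential $v:\mathbb R^3\to[0,\infty]$ is *admissible* if it is radial, compactly supported, bounded below by a positive constant near $0$, and integrable outside a possible spherical hard core. We normalise its scattering length to $1$.

We take $\hbar=2m=k_B=1$ and scale the temperature to $1$. The dilute limit of a fixed potential is then the limit $a\to0$ for $v_a=a^{-2}v(\cdot/a)$. We set $g=8\pi a$. On $\Lambda=(\mathbb R/L\mathbb Z)^3$, let
$$
H^{(n)}=-\sum_{i=1}^n\Delta_i+\sum_{i<j}v_a(x_i-x_j),\qquad \Gamma=\frac1Z\bigoplus_{n\ge0}e^{-H^{(n)}+\mu n},
$$
acting on the bosonic Fock space. With $b,b^*$ the annihilation and creation operators, the correlation functions are
$$
\gamma_m(x;y)=\operatorname{Tr}\big(b^*(y_1)\cdots b^*(y_m)\,b(x_1)\cdots b(x_m)\,\Gamma\big).
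$$
The density is $\rho=\gamma_1(0;0)$ and the condensate density is $\rho_0=L^{-6}\iint\gamma_1$. We also write
$$
\rho_L=\frac1{L^3}\sum_{k\ne0}\frac1{e^{k^2}-1},\qquad \rho_*=\lim_{L\to\infty}\rho_L=\frac{\zeta(3/2)}{(4\pi)^{3/2}}.
$$

### 1.4. Statement of the main results

**Theorem 1.3** (Comparison with $\Phi^4_3$). *Let $v$ be admissible, $A>1$ and $t_0>0$. There is a function $\mu_*(a,L)=2g\rho_*+O_\prec(g^2)$ with the following property. Let $a$ be sufficiently small and let*
$$
g^{-1}\le L\le g^{-A},\qquad |t|\le t_0,\qquad \mu=\mu_*+g^2t,\qquad \delta=g^{1/10}.
$$
*Then*
$$
\sqrt{\sigma(t-\delta,gL)}-\delta\le\sqrt{\rho_0/g}\le\sqrt{\sigma(t+\delta,gL)}+\delta, \tag{1.4}
$$
$$
r(t-\delta,gL)-\delta\le\frac{\rho-\rho_L}{g}\le r(t+\delta,gL)+\delta. \tag{1.5}
$$

**Theorem 1.4** (The condensation threshold). *Let $\gamma>1$, $L=a^{-\gamma}$ and $\mu=\mu_*+g^2t$, with $t$ fixed.*

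1. *We have*
$$
\liminf_{a\to0}\frac{\rho_0}{g}>0\quad\text{if }t>t_c,\qquad\qquad \liminf_{a\to0}\frac{\rho_0}{g}=0\quad\text{if }t<t_c.
$$
*More precisely, the lower and upper limits of $\rho_0/g$ equal $\sigma_-(t)$ and $\sigma_+(t)$ at the continuity points of these functions.*
2. *Every limit point of $(\rho-\rho_*)/g$ lies in $[\mathfrak p'(t-),\mathfrak p'(t+)]$.*

Let us comment on these statements. The threshold $t_c$ and the limiting functions depend neither on $v$ nor on $\gamma$. For large $-t$, the $\Phi^4_3$ theory is weakly coupled and known to be massive (see [5, 9]), so that $t_c$ is finite. We use this fact only in the present discussion.

By part 2, the density at which the normal phase ends is $\rho_*+g\,\mathfrak p'(t_c-)+o(g)$. Restoring the temperature and solving for it gives (1.2) in these boxes, with
$$
c_*=-\frac{256\pi^3}{3\,\zeta(3/2)^{4/3}}\;\mathfrak p'(t_c-)\ge0.
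$$
This is the constant predicted in [3].

We do not prove condensation for $L\to\infty$ at fixed $a$. We also leave open three questions about $\Phi^4_3$ alone: whether $\sigma_-=\sigma_+$, whether $\mathfrak p$ is differentiable at $t_c$, and whether $c_*>0$.

### 1.5. Strategy of proof

We first measure the gas in coherent states, as in [18], and compute the resulting distribution by a convergent cluster expansion. Effective actions of this kind were constructed for lattice bosons in [2]. The error per unit volume is an arbitrary power of $g$, which is the reason that polynomial volumes are accessible.

Next we integrate out the scales below $g^{-3/4}$, using Polchinski's equation in Wick-ordered form [25, 26]. The gas and the lattice model then differ by a small interaction of indefinite sign. Summed over the box, this interaction is still very large, so it cannot be treated by perturbation theory.

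The main new step is to show that such an interaction becomes ferromagnetic after a change of variables and a small increase of $t$. The use of changes of variables to modify an interaction goes back to Wegner [29]. Here it allows us to apply Ginibre's inequality, which does not depend on the volume.

### 1.6. Structure of the paper

Section 2 treats the quantum system and Section 3 the classical effective actions. Section 4 reduces these to a ferromagnet. The results above are proved in Section 5. Appendix A verifies the logarithmic counterterm in (1.3).

## 2. Analysis of the quantum system

### 2.1. General framework and setup of the perturbative expansion

Throughout, $g^{-1}\le L\le g^{-A}$, and we fix an integer $M\ge100(3A+10)$. Two finite measures on fields *agree* if the ratio of their masses is $1+O_\prec(g^{10})$ and the normalised laws of $\hat\phi_0$ differ by $O_\prec(g^{10})$ in total variation.

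A *polynomial* is a constant plus a sum of terms
$$
\int K(dx,dy)\prod_{i=1}^m\bar\phi(x_i)\phi(y_i),
$$
where $K$ is a real finite measure, symmetric under $x\leftrightarrow y$. We call $m$ the *degree*. Degrees stay bounded as $g\to0$. If $K$ is translation invariant, its *mass* is $|\Lambda|^{-1}\int K$.

For $\ell\ge1$, we write $F\prec_\ell\eta$ if the nonconstant terms of $F$ can be represented, on the fields under consideration, by kernels with
$$
\ell^{-m}\sup_z\int_{|x_1-z|\le\ell}\big(1+\operatorname{diam}(x,y)/\ell\big)^N\,|K|(dx,dy)\prec\eta\qquad\text{for every }N. \tag{2.1}
$$
This is the condition $F\prec_1\eta$ in *rescaled units*, that is, for the field $\ell^{1/2}\phi(\ell\,\cdot)$.

The coupling at scale $\ell$ is $\lambda=g\ell$. A formal series $V=\sum_{j\ge1}s^jV^{(j)}$ is *regular at scale $\ell$* if $V^{(j)}$ has degree at most $j+1$ and $V^{(j)}\prec_\ell\lambda^j$. We put $[V]=\sum_{j\le M}V^{(j)}$.

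For a real symmetric kernel $G$, let
$$
\Delta_G=\iint G(x,y)\frac{\delta^2}{\delta\phi(x)\,\delta\bar\phi(y)},\qquad \mathcal R_GV=\log\big(e^{\Delta_G}e^V\big).
$$
The second expression is a formal series, given by the connected graphs with vertices from $V$ and lines $G$. We have $\mathcal R_G\mathcal R_{G'}=\mathcal R_{G+G'}$. If
$$
|G(x,y)|\prec\ell^{-1}(1+|x-y|/\ell)^{-N}\qquad\text{for every }N, \tag{2.2}
$$
then $\mathcal R_G$ preserves regularity at scale $\ell$. To see this, integrate along a spanning tree and bound the other lines by their suprema.

Let $\Delta_G^\times$ be the part of $\Delta_G$ that joins the two factors of a product. With $\mathcal W=e^{\Delta_G}V$, the second cumulant gives
$$
e^{\Delta_{G'}}\mathcal R_{G-G'}V=\mathcal W+\tfrac12\big(e^{\Delta_G^\times}-e^{\Delta_{G'}^\times}\big)(\mathcal W,\mathcal W)+\text{terms at least cubic in }\mathcal W. \tag{2.3}
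$$

### 2.2. The two-body problem

Let $D_T=e^{2T\Delta}-e^{T(2\Delta-v_a)}$ on $\mathbb R^3$.

**Lemma 2.1.** *For $T\le1$,*
$$
\Big|\langle e_{p'},D_Te_p\rangle-g\int_0^Te^{-2(T-t)p'^2-2tp^2}\,dt\Big|\le Ca^2\log(1/a)\,(1+|p|+|p'|).
$$

*Proof.* Let $1-w$ be the zero-energy scattering solution. By [21, Appendix C], we have $0\le w\le1$, $w=a/|x|$ for $|x|\ge Ca$, and $\int|\nabla w|^2\le Ca$. Moreover, $\nu=-2\Delta w$ is a positive measure of mass $g$.

Put $\psi_t=e^{-2tp^2}e_p$. The operator $\partial_t-2\Delta+v_a$ maps $(1-w)\psi_t$ to $4\nabla w\cdot\nabla\psi_t$, and $\partial_t-2\Delta$ maps it to $4\nabla w\cdot\nabla\psi_t-\nu\psi_t$. Subtracting the two Duhamel formulas gives
$$
D_Te_p=\int_0^Te^{2(T-t)\Delta}(\nu\psi_t)\,dt+D_T(we_p)-4\int_0^TD_{T-t}(\nabla w\cdot\nabla\psi_t)\,dt.
$$
We pair this with $e_{p'}$. Replacing $\nu$ by $g\delta_0$ costs $Ca^2|p-p'|$. The kernel of $D_t$ is symmetric and nonnegative. For $t\le1$, the probability of hitting a ball gives $D_t1(x)\le C\min(1,a/|x|)e^{-c|x|^2}$. Integrating this against $w+|\nabla w|$ bounds the last two terms. ∎

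### 2.3. Bounds on the correlation functions

Let $P=e^\Delta$, $\tau=\lceil1/g\rceil$ and $h_x=P^\tau(x,\cdot)$. Then $\|h_x\|_2^2\le C\tau^{-3/2}$. A *leg* of a path is its restriction to an interval $[j,j+1]$, viewed as a path on $[0,1]$. For a family of legs, $U$ denotes the sum over pairs of $\int_0^1v_a(\omega(t)-\omega'(t))\,dt$.

Ginibre's representation [15] states that
$$
\gamma_m(x;y)=\sum_{\pi\in S_m}\sum_{k_1,\dots,k_m\ge1}e^{\mu\sum_i k_i}\int\prod_i\mathbb W^{k_i}_{x_i,y_{\pi(i)}}(d\omega_i)\;\Xi(\omega). \tag{2.4}
$$
Here $\mathbb W^k_{x,y}$ is the unnormalised bridge measure of duration $k$, and $Z\,\Xi(\omega)$ is the partition function of the loop gas in the presence of the legs of $\omega$, including their mutual interaction. Since $v\ge0$, disjoint families of legs satisfy $\Xi(\mathfrak a\cup\mathfrak b)\le e^{-U(\mathfrak a)}\,\Xi(\mathfrak b)$.

**Lemma 2.2.** *Let $S_j=\mathbb E\,e^{-U}$ for the legs of $j$ independent Brownian paths of duration $\tau$ with initial density $h_0$. For every $\varepsilon\in(0,1)$ there is $K\ge1$ such that $S_j\le\varepsilon^j$ for all $j\ge K\sqrt\tau$ and all small $a$.*

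*Proof.* Fix a small $\delta>0$. Call a leg good if it starts within distance $D\sqrt\tau$ of $0$ and its increment over $[0,3\delta^2]$ is at most $6\delta$. For large $D$, each path has at least $\tau/4$ good legs with probability at least $1-\varepsilon^2/16$. Hence there are at least $j\tau/8$ good legs, outside an event of probability $(\varepsilon/2)^j$.

Cover the ball of radius $D\sqrt\tau$ by $C(D/\delta)^3\tau^{3/2}$ cells of side $\delta$. For large $K$, we can then form $j\tau/32$ disjoint pairs of good legs starting in a common cell.

Condition on the positions of all legs at times $0$ and $3\delta^2$. The bridges between these times are independent. For each pair, keep only the interaction in the middle third of the bridges, and rescale space by $\delta$. Lemma 2.1, integrated against the Fourier transforms of two Gaussians, shows that the expected Boltzmann factor is at most $1-ca/\delta$. The product over pairs is at most $e^{-cj/\delta}$, which is below $(\varepsilon/2)^j$ for small $\delta$. ∎

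**Proposition 2.3.** *If $|\mu|\le Cg$, then $0\le\gamma_m(x;y)\le C^mm!$ for all $m\le\sqrt\tau$.*

*Proof.* Take $\varepsilon$ and $K$ as in Lemma 2.2. Let $q=\lceil2K\sqrt\tau\rceil$, and define $Y$ by $Y^q=\operatorname{Tr}(b(h_0)^qb^*(h_0)^q\Gamma)$. It is finite by superstability.

Antinormally ordered expectations are moments of the Husimi measure, the distribution of $\Gamma$ in coherent states. For nonnegative test functions they dominate the normally ordered ones. Hölder's inequality, translation invariance and the Cauchy–Schwarz inequality therefore give
$$
\langle h_{x_1}\otimes\dots\otimes h_{x_i},\,\gamma_i\,h_{y_1}\otimes\dots\otimes h_{y_i}\rangle\le Y^i\qquad(i\le q). \tag{2.5}
$$

Apply (2.4) to $N_j=\langle h_0^{\otimes j},\gamma_jh_0^{\otimes j}\rangle$, for $j\le q$. We discard all interactions of the paths of duration at most $3\tau$. Each of these contributes at most $C\tau\|h_0\|_2^2\le C\tau^{-1/2}$.

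From each of the $i$ longer paths we remove the first $2\tau$ legs. Of the interactions involving removed legs, we keep only those among the first $\tau$ legs of these paths. The remaining pieces sum to an expression of the form (2.5). Hence
$$
N_j\le C^j\sum_{i\le j}(j-i)!\;\tau^{-(j-i)/2}S_iY^i.
$$
Normal ordering now gives
$$
Y^q=\sum_{j\le q}\binom qj^2(q-j)!\,\|h_0\|_2^{2(q-j)}N_j\le C^q\max_{i\le q}K^{q-i}S_iY^i,
$$
with $C$ independent of $\varepsilon$ and $K$. Choose $\varepsilon<C^{-2}$. If $Y\ge K$, Lemma 2.2 excludes a maximum at $i\ge q/2$. A maximum at $i<q/2$ gives $Y\le C^2K$. Thus $Y$ is bounded.

Finally, apply (2.4) pointwise. A path of duration at most $2\tau$ contributes $C\sum_{k\le2\tau}P^k(x,y)\le C$. From every longer path we remove $\tau$ legs at each end, and then use (2.5). ∎

### 2.4. Bounds on the Ursell kernels

Partition $\Lambda$ into equal cubes of side between $1$ and $2$. The Ursell kernels are
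$$
U_m(x;y)=\int\prod_{i=1}^m\mathbb W^1_{x_i,y_i}(d\omega_i)\sum_{\text{connected graphs}}\ \prod_{\text{edges }ij}\big(e^{-U(\omega_i,\omega_j)}-1\big).
$$
For a kernel $K$ with each variable in a prescribed cube, let $|K|_*$ be the infimum of $\sum_l\|F_l\|_2\|F'_l\|_2$ over all majorants $|K(x;y)|\le\sum_lF_l(x)F'_l(y)$. For general $K$, we sum this over all choices of cubes. The norm is submultiplicative under tensor products.

**Lemma 2.4.** *We can write $U_m=\sum_XU_{m,X}$, where $X$ runs over connected sets of cubes and contains all variables of $U_{m,X}$. For every $N$, the quantity*
$$
\frac1{m!}\sup_B\sum_{X\ni B}e^{N|X|}\,|U_{m,X}|_*
$$
*is at most $C_N^m\,a^{(m-1)/48}$, and it is $\prec a^{m-1}$ for fixed $m$. The same holds for paths of duration $1/2$.*

*Proof.* Write $\omega\sim\omega'$ if the two paths are within distance $Ca$ at some time. Penrose's tree-graph inequality (see [6]) bounds the sum over connected graphs by $\sum_{\mathcal T}\prod_{ij\in\mathcal T}\mathbf 1(\omega_i\sim\omega_j)$, where $\mathcal T$ runs over trees. Fix a tree, with degrees $d_i$.

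Call a path *tame* if its Hölder seminorm of order $\frac12-\varepsilon$ is at most $a^{-\varepsilon}$. Let $\omega$ be tame, with endpoints $x,y$. If $\omega'$ is tame and $\omega\sim\omega'$, then the paths are within distance $Ca^{1-3\varepsilon}$ at an interior point $t$ of a time grid of mesh $a^2$.

For $t\le\frac12$, this event has $\mathbb W^1_{x',y'}$-measure at most $Ca^{3-9\varepsilon}t^{-3/2}$, and it forces $|x-x'|\le Ca^{-3\varepsilon}\sqrt t$. The case $t\ge\frac12$ is symmetric. Summing over the grid gives
$$
\mathbb W^1_{x',y'}(\omega'\text{ tame},\ \omega'\sim\omega)\le Ca^{1-12\varepsilon}\big(1+|x-x'|^{-1}\big)\big(1+|y-y'|^{-1}\big).
$$
Paths that are not tame have measure at most $Ce^{-ca^{-2\varepsilon}}\le(Ca)^d(d!)^{1/(2\varepsilon)}$, for every $d\ge1$. We sum over the set of such paths and integrate the remaining forest from its leaves. The tree integral is then at most
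$$
I=C^ma^{(1-12\varepsilon)(m-1)}F(x)F(y)\prod_i(d_i!)^{1/(2\varepsilon)},\qquad F(x)=\prod_{ij\in\mathcal T}\big(1+|x_i-x_j|^{-1}\big).
$$
On any product of cubes we have $\|F\|_2\le C^m$, again by integrating leaves.

Let $X_i$ be the set of cubes within distance $1$ of $\omega_i$, and decompose $U_m$ according to $X=\bigcup_iX_i$. Each half of a bridge is dominated by a constant times Wiener measure. So a given $X_i$ has measure at most $Ce^{-c|X_i|^2}$. For $\theta\in(0,1)$, the tree integral with prescribed sets $X_i$ is therefore at most
$$
C^m I^\theta\prod_ie^{-c(1-\theta)|X_i|^2},
$$
and $F^\theta\le F$.

Sets joined by an edge must intersect. Summing over the $X_i$ and over the cubes of the variables, with weight $e^{N|X|}$, costs $C^m\prod_i(d_i!)^{1/2}$. Cayley's formula gives $\sum_{\mathcal T}\prod_id_i!\le C^mm!$. The first bound follows with $\theta=\varepsilon=1/24$, and the second with $\theta\uparrow1$ and $\varepsilon\downarrow0$. ∎

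### 2.5. The first-order term

For the Bose gas, let $G$ be the multiplier $(1-e^{-k^2})^{-1}$, set equal to zero at $k=0$. Its kernel is a delta function plus a bounded function.

**Lemma 2.5.** *The polynomial $F=\frac12\langle\phi^{\otimes2},U_2\phi^{\otimes2}\rangle$ has mass $-g/2+O_\prec(g^2)$. The constant term of $e^{\Delta_G}F$ is $L^3(-g\rho_L^2+O_\prec(g^2))$. Its part of degree one is a multiplier $\Sigma$, and uniformly in $k$,*
$$
\Sigma(k)=-2g\rho_Le^{-k^2}+O_\prec(g^2).
$$

*Proof.* Let $U'$ be the two-body kernel for duration $1/2$, and let $P'=P^{1/2}\otimes P^{1/2}$. The semigroup property gives $U_2=P'U'+U'P'+U'^2$. By Lemma 2.4, the last term contributes only to the stated errors.

Put $p=(k-q)/2$. The direct and exchange matrix elements of $U'$ on $e_k\otimes e_q$ are $-L^3e^{-(k+q)^2/4}\langle e_{\pm p},D_{1/2}e_p\rangle$, up to a negligible contribution from paths meeting two periodic images of the potential. By Lemma 2.1, both matrix elements of $P'U'+U'P'$ equal
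$$
L^3\Big(-g\,e^{-k^2-q^2}+O_\prec\big(g^2e^{-(k^2+q^2)/4}\big)\Big).
$$
The claims follow from $L^{-3}\sum_q\hat G(q)e^{-q^2}=\rho_L$. ∎

We set $\mu_1=-\Sigma(0)$ and assume from now on that $\mu=\mu_1+\mu_2$ with $\mu_2\prec g^2$. With $z(s)=e^{s\mu_1+s^2\mu_2}$, define
$$
\mathcal U=(z(s)-1)\langle\phi,P\phi\rangle+\sum_{m\ge2}\frac{s^{m-1}z(s)^m}{m!}\langle\phi^{\otimes m},U_m\phi^{\otimes m}\rangle. \tag{2.6}
$$

### 2.6. The classical action and the remainder term

Let $\Pi$ be the orthogonal projection onto the functions which, on each cube, are polynomials of degree at most $\kappa=\lceil\log(1/g)\rceil$ in each coordinate. Its kernel is bounded by $C\kappa^6$. The Taylor remainder of the heat kernel carries a factor $C^\kappa/\sqrt{\kappa!}$. Hence the kernels of $(1-\Pi)P$ and $P-\Pi P\Pi$ are bounded by a negligible multiple of $e^{-c|x-y|^2}$.

Let $Q$ be the Husimi measure of $\Gamma$ on $\operatorname{Ran}\Pi$. This space contains the constants, so
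$$
\int|\hat\phi_0|^2\,dQ=\rho_0+L^{-3}. \tag{2.7}
$$

**Proposition 2.6.** *The series $\mathcal R_{1-\Pi}\,\mathcal U$ is regular at scale $1$, and its constant term of order $j$ is $\prec g^jL^3$. For every sufficiently large slow $R$, the measure $ZQ$ agrees with*
$$
\pi^{-\operatorname{rank}\Pi}\exp\Big(-\langle\phi,(1-P)\phi\rangle+[\mathcal R_{1-\Pi}\,\mathcal U](\phi)\Big)\mathbf 1_{\|\phi\|\le R}\;d\phi.
$$

*Proof.* Factorise Fock space according to $\Pi$ and $1-\Pi$. Let $\Theta$ project onto the states with at most $R_1=\lceil\log^2(1/g)\rceil$ particles of the second kind in every cube. With $e^\phi$ the unnormalised coherent vector, set
$$
\mathcal Z(\phi)=Z\operatorname{Tr}\big((|e^\phi\rangle\langle e^\phi|\otimes\Theta)\,\Gamma\big)\ge0.
$$
Apply Proposition 2.3 with $m$ a small multiple of $R_1$. Outside negligible probability, no cube contains more than $R_1$ particles. Likewise, under $Q$, all Legendre coefficients of $\phi$ are at most $\log(1/g)$.

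Thus $\pi^{-\operatorname{rank}\Pi}e^{-\|\phi\|_2^2}\mathcal Z(\phi)\mathbf 1_{\|\phi\|\le R}\,d\phi$ is obtained from $ZQ$ by removing a negligible fraction of its mass. Since $\hat\phi_0$ has bounded fourth moment, this also changes (2.7) negligibly.

Let $\mathcal U_s$ be (2.6) plus $s\langle\phi,(P-\Pi P\Pi)\phi\rangle$, now viewed as a function of $s\in\mathbb C$. By the Mayer expansion, $Z\langle e^\phi,\Gamma e^\phi\rangle=\exp(\langle\phi,\Pi P\Pi\phi\rangle+\mathcal U_1(\phi))$ as a power series in $\phi$. Taking the trace in an occupation number basis gives
$$
\mathcal Z(\phi)=e^{\langle\phi,P\phi\rangle}\,(\mathcal De^{\mathcal U_1})(\phi),\qquad \mathcal D=\prod_B\sum_{r\le R_1}\frac1{r!}\big(\Delta_{\mathbf 1_B(1-\Pi)}\big)^r.
$$
The estimates below show that this series converges absolutely.

Consider a monomial of degree $m$ with each variable in a prescribed cube. The operator $\mathcal D$ contracts at most $R_1$ pairs in each cube, which gives at most $(4R_1)^m$ terms. The absolute value of the kernel of $1-\Pi$ has slow norm on $L^2$. By the Cauchy–Schwarz inequality, there is a slow $S$ such that
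$$
\big|\mathcal D\langle\phi^{\otimes m},K\phi^{\otimes m}\rangle\big|\le S^m|K|_*\qquad(\|\phi\|\le R). \tag{2.8}
$$

Decompose $\mathcal U_s=\sum_X\mathcal U_{s,X}$ by Lemma 2.4. For the one-body terms, take $X$ to be a shortest chain of cubes joining the two variables. Let $|\mathcal U_{s,X}|$ be the sum of the majorants (2.8). For fixed $N$, small $g$ and $|s|\le g^{-1/100}$, we have
$$
\sum_{X\ni B}e^{N|X|}\,|\mathcal U_{s,X}|\le1.
$$

Expand $e^{\mathcal U_s}$ and group overlapping sets. As $\mathcal D$ factorises over cubes, $\mathcal De^{\mathcal U_s}$ is the partition function of a gas of disjoint connected sets $Y$. Their activities are bounded by $e^{-N|Y|}\sum_n|Y|^n/n!=e^{-(N-1)|Y|}$.

For large $N$, the Kotecký–Preiss theorem [17] states that such a partition function has a logarithm which is analytic in the activities and bounded by the number of cubes. By Cauchy's estimate, truncating this logarithm at order $M$ in $s$ costs $CL^3g^{M/100}\le Cg^{10}$ at $s=1$.

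The terms up to order $M$ have degree at most $2M$, so $\mathcal D$ acts on them as $e^{\Delta_{1-\Pi}}$. Those containing $P-\Pi P\Pi$ are negligible, and the others sum to $[\mathcal R_{1-\Pi}\,\mathcal U]$. The size bounds follow by applying the proof of (2.8) and the second bound of Lemma 2.4 to each connected graph. Finally, a connected graph with $n$ vertices has at least $n-1$ lines, which bounds its degree at order $j$ by $j+1$. ∎

## 3. Analysis of the classical system

### 3.1. General framework

We treat two kinds of *model* on $\Lambda$ together. Each has a dispersion $\mathcal E(k)=k^2+O(|k|^4)$, a covariance $G=\mathcal E^{-1}$ with the constant mode removed, a series $\mathcal U$, and a reference density $\varrho$.

- For the *Bose gas*, $\mathcal E=1-e^{-k^2}$, the series is (2.6), and $\varrho=\rho_L$.
- A *lattice model* has spacing $b\in[\frac12,1]$, with $n=L/b$ even. It is (1.3) with $\mathcal L=gL$, written for the field $g^{1/2}\phi(g\,\cdot)$. Here $\mathcal E$ is the symbol of the negative lattice Laplacian and $\varrho=G(0,0)$. With Wick ordering relative to $G$, and integrals denoting Riemann sums,
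$$
\mathcal U=-\frac{sg}2\int{:}|\phi|^4{:}+s^2\mu_2\int|\phi|^2,\qquad \mu_2=g^2\Big(t+\frac{\log(gb)}{8\pi^2}\Big).
$$

We allow $|t|\le\log(1/g)$.

**Lemma 3.1.** *In a lattice model, $\|\phi\|\le C\log(1/g)$ outside an event of negligible probability, which also contributes negligibly to $\mathbb E|\hat\phi_0|^2$.*

*Proof.* By Gaussian domination, the values of $\xi=\phi-\hat\phi_0$ have uniformly Gaussian tails. Given $\xi$, the variable $y=\hat\phi_0$ has density proportional to $\exp(-\int(\frac g2|y+\xi|^4+O(g)|y+\xi|^2))$. For $|y|\ge C(1+\|\xi\|)$, this is at most $e^{-cgL^3|y|^4}$ times its minimum on the unit disc. ∎

Fix a smooth, radially nonincreasing $\chi$ which equals $1$ for $|k|\le\frac12$ and vanishes for $|k|\ge1$. For $M\le\ell\le\ell_*:=g^{-3/4}$, define
$$
\hat G_\ell(k)=\frac{\chi(\ell k)}{k^2+\chi(\ell k)(\mathcal E(k)-k^2)},\qquad \hat G_\ell(0)=0.
$$
This decreases with $\ell$, and $\hat G-\hat G_\ell$ is smooth, nonnegative and zero near $k=0$. Let $\nu_\ell$ be the product of Lebesgue measure on the constant mode and the Gaussian measure with covariance $G_\ell$.

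On fields $\psi$ with frequencies $|k|\le1/\ell$, define
$$
V_\ell=\mathcal R_{G-G_\ell}\,\mathcal U,\qquad W_\ell=e^{\Delta_{G_\ell}}V_\ell.
$$
Only the orders $j\le M$ are used. They are translation invariant even for a lattice model, because $2M+2$ such frequencies cannot add up to a nonzero reciprocal lattice vector.

At $\ell=M$, both series are regular, with constant terms $\prec g^jL^3$. For a lattice model this follows from (2.2). For the gas it follows from Proposition 2.6, (2.2) and the identity
$$
G-G_M=(1-\Pi)+\Pi(G-G_M)\Pi+\text{a negligible, rapidly decaying kernel}. \tag{3.1}
$$
To verify (3.1), note that $G-G_M-1$ has a smooth symbol with Gaussian decay, and use Taylor's formula as for $P$.

### 3.2. Bounds on the explicit terms

Put $\dot G_\ell=-\ell\partial_\ell G_\ell$. Differentiating the definition gives the Wick-ordered flow equation
$$
\ell\partial_\ell W_\ell^{(j)}=\sum_{i=1}^{j-1}B_\ell\big(W_\ell^{(i)},W_\ell^{(j-i)}\big),\qquad B_\ell=\tfrac12\Delta^\times_{\dot G_\ell}\,e^{\Delta^\times_{G_\ell}}. \tag{3.2}
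$$
The kernel $\dot G_\ell$ satisfies (2.2), and $|G_\ell|\le C/\ell$. Hence $F\prec_\ell\eta$ and $F'\prec_\ell\eta'$ imply $B_\ell(F,F')\prec_\ell\eta\eta'$, with constant term $\prec\eta\eta'(L/\ell)^3$. For the difference of the operators $B_\ell$ of two models, these bounds gain a factor $\ell^{-2}$.

**Lemma 3.2.** *Let $F$ be translation invariant and homogeneous of degree $m$, with $F\prec_{\ell'}\eta$. Let $\ell\ge\ell'$, and restrict to frequencies $|k|\le1/\ell$. Then $F\prec_\ell(\ell/\ell')^{3-m}\eta$. If $m\le2$ and $F$ has mass zero, then $F\prec_\ell\eta$.*

*Proof.* The first claim follows from (2.1). For the second, convolve every variable with a Schwartz function at scale $\ell$ which reproduces the fields, and Taylor expand these functions about $x_1$. The leading term vanishes because the mass does, and this gains $\ell'/\ell$. If $m=1$, the kernel is even, so the next term vanishes too. ∎

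**Proposition 3.3.** *The series $W_\ell$ and $V_\ell$ are regular at scale $\ell$, uniformly for $M\le\ell\le\ell_*$. Up to a term independent of $\mu_2$, the constant term of $[W_\ell]$ is*
$$
\mu_2\varrho L^3+O_\prec\big(\lambda^4(L/\ell)^3\big). \tag{3.3}
$$

*Proof.* The coefficient $W^{(1)}=e^{\Delta_G}\mathcal U^{(1)}$ does not depend on $\ell$. Its part of degree one has mass zero, by the choice of $\mu_1$ for the gas and by Wick ordering on the lattice. Lemmas 2.5 and 3.2 give
$$
W^{(1)}+\frac g2\int|\psi|^4\prec_\ell g. \tag{3.4}
$$
For $j\ge2$, we integrate (3.2) inductively. The source at scale $\ell'$ contributes $\prec(\ell/\ell')^2(g\ell')^j\le\lambda^j$, and the integration costs at most a logarithm. This proves regularity, which passes to $V_\ell=e^{-\Delta_{G_\ell}}W_\ell$.

For constant terms, the amplification factor is $(\ell/\ell')^3$. So the orders $j\ge4$ belong to the error in (3.3). By (2.3), the dependence on $\mu_2$ at order two is exactly $\mu_2\varrho L^3$.

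At order three, a lattice model has no dependence on $\mu_2$, since its $W^{(1)}$ has no part of degree one. For the gas, (2.3) and Lemma 2.5 show that this dependence is
$$
\mu_2L^3\big(\mu_1\rho_L-2g\rho_L^2+O_\prec(g^2)\big)+\mu_2\sum_{k\ne0}\big(\hat G^2-\hat G_\ell^2\big)(k)\,e^{-k^2}\big(\mu_1e^{-k^2}+\Sigma(k)\big).
$$
By Lemma 2.5, this is $\prec g^4\ell L^3=\lambda^4(L/\ell)^3$. ∎

### 3.3. Comparison of the explicit terms

Let $\mathfrak m$ be the mass of the part of degree one of $W^{(2)}_{\ell_*}$. By (2.3), $\mathfrak m-\mu_2$ is independent of $\mu_2$, and it is $\prec g^2$.

For the gas, choose $\mu_2^*$ so that $\mathfrak m$ equals its value in the lattice model with $n=2\lceil L/2\rceil$ and $t=0$. We define
$$
\mu_*=\mu_1+\mu_2^*,\qquad \mu_2=\mu_2^*+g^2t.
$$
Since $\rho_L-\rho_*\prec1/L$, we have $\mu_*=2g\rho_*+O_\prec(g^2)$. By this choice and Lemma A.1, any two models with the same $g$ and $L$ satisfy
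$$
\delta:=g^{-2}(\mathfrak m'-\mathfrak m)=t'-t+O_\prec(g^{1/2}). \tag{3.5}
$$

**Proposition 3.4.** *At $\ell=\ell_*$, for every $j\le M$,*
$$
W'^{(j)}-W^{(j)}-\mathbf 1_{j=2}\,\delta g^2\int|\psi|^2\ \prec_\ell\ g+|\delta|\lambda^3.
$$
*The same holds for $V$ in place of $W$.*

*Proof.* For $j=1$, the difference is $\prec_\ell g$ at every scale, by (3.4).

For $j=2$, the initial difference is $\prec g^2$. The difference of the sources in (3.2) at scale $\ell'$ is $\prec_{\ell'}g^2\ell'$. By Lemma 3.2, its contribution at scale $\ell$ is $\prec_\ell g\lambda$, apart from the mass in degree one.

That mass changes at rate $\prec g^2/\ell'$ per unit of $\log\ell'$. We integrate it backwards from $\ell_*$, and find that its value at $\ell$ is $\delta g^2+O_\prec(g^2/\ell)$. Therefore, at every scale,
$$
W'^{(2)}-W^{(2)}-\delta g^2\int|\psi|^2\prec_\ell g\lambda.
$$

For $j\ge3$, induction in (3.2) bounds the difference by $g\lambda^{j-1}+|\delta|\lambda^j$, because both terms grow at least as fast as $\ell^2$. Applying $e^{-\Delta_{G_\ell}}$ and using $|G_\ell-G'_\ell|\le C\ell^{-3}$ gives the claim for $V$. ∎

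### 3.4. Bounds on the remainder term

We now show that the truncated series describe the actual measures. We use rescaled units, in which the torus has side $L/\ell\ge1/\lambda$. Put $R_*=g^{-1/100}$, and recall that $\lambda\le g^{1/4}$.

**Lemma 3.5.** *There is a slow $R_0$ such that all but a negligible fraction of the mass of $e^{[V_\ell]}\mathbf 1_{\|\psi\|\le R_*}\,d\nu_\ell$ lies in $\{\|\psi\|\le R_0\}$.*

*Proof.* Let $\mathsf M$ be the multiplier $k^2\hat G_\ell(k)$, extended by $1$ at $k=0$. It has compact support and satisfies $|\partial^\alpha(\mathsf M-1)|\le C_\alpha|k|^{2-|\alpha|}$ near $0$. A dyadic decomposition shows that its kernel is $O((1+|x|)^{-5})$.

The finite-dimensional diffusion
$$
d\psi=(\Delta\psi+F)\,dt+\sqrt{2\mathsf M}\,dB,\qquad F=\mathsf M\,\frac{\delta[V_\ell]}{\delta\bar\psi},
$$
killed when $\|\psi\|=2R_*$, is symmetric with respect to $e^{[V_\ell]}d\nu_\ell$. It is enough to show that, from any initial value with $\|\psi\|\le R_*$, it survives until time $1/\lambda$ and is then slow, outside negligible probability. Symmetry then bounds the mass of the large ball by that of the small one, up to a negligible relative error.

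As in [7], write $\psi=Y+\xi$, where $\xi$ solves the linear equation with zero initial value. The variance of $\xi$ is bounded for $t\le1/\lambda$. Hence $\sup_t\|\xi\|\le\log(1/g)$ outside negligible probability.

Before killing, we have $\|F\|\prec\lambda R_*^3$. The heat equation gives $\|\nabla Y\|\prec R_*t^{-1/2}+\lambda R_*^3t^{1/2}$. Now replace each factor $Y(x')$ in $F(x)$ by $Y(x)$. The quartic part of $V^{(1)}_\ell$ has mass $-\lambda/2+O_\prec(\lambda^2)$, so
$$
F=-\lambda|Y|^2Y+O_\prec\big(\lambda(1+|Y|^2)+\lambda R_*^2\|\nabla Y\|+\lambda^2R_*^5\big).
$$
Consequently, for some slow $S\ge1$,
$$
\partial_t|Y|\le\Delta|Y|-\tfrac\lambda2|Y|^3+\lambda S+\epsilon(t),\qquad \int_0^{1/\lambda}\epsilon(t)\,dt\prec\lambda^{1/2}R_*^5\le g^{3/40}.
$$
By the maximum principle, $\|Y(t)\|\le y(t)+1$, where $y'=-\frac\lambda2y^3+\lambda S$ and $y(0)=R_*$. Thus the process is not killed, and $\|Y(1/\lambda)\|\le CS^{1/3}$. ∎

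In the next lemma, $\psi$ has one of the reference measures $\nu'$ above, and $\phi=\iota\psi+\zeta$ has law $\nu$. The map $\iota$ is the identity, restriction to a lattice, or $\Pi$. The field $\zeta$ is an independent centred Gaussian field in the corresponding finite-dimensional space, whose covariance $G'$ satisfies (2.2).

**Lemma 3.6.** *Let $V$ be regular, and suppose that the following hold.*

1. *For $\|\psi\|\le R_*$, the value $[\mathcal R_{G'}V](\iota\psi)$ differs negligibly from $[V'](\psi)$.*
2. *The measure $e^{[V']}d\nu'$ satisfies the conclusion of Lemma 3.5.*
3. *Conditionally on $\phi$ with $\|\phi\|$ slow, $\|\psi\|$ is slow outside negligible probability.*

*Then there is a slow $R_0$ with the following property. For every slow $R\ge R_0$, the measure $e^{[V]}\mathbf 1_{\|\phi\|\le R}\,d\nu$ has all but a fraction $O(g^{10})$ of its mass in $\{\|\phi\|\le R_0\}$. If $\hat\zeta_0=0$, it agrees with $e^{[V']}\mathbf 1_{\|\psi\|\le R}\,d\nu'$. In general, this holds after a random shift of $\hat\phi_0$ by $O_\prec(\lambda^{3/2})$.*

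*Proof.* We first claim that, for $\|\psi\|\le R_*$ and any $R'$ between a suitable slow quantity and $R_*$,
$$
\mathbb E\big[e^{[V](\iota\psi+\zeta)}\mathbf 1_{\|\zeta\|\le R'}\big]=e^{[V'](\psi)}\big(1+O(g^{10})\big). \tag{3.6}
$$
Let $\zeta_t$ be the Brownian motion with $\zeta_1=\zeta$. The function $v_t=[\mathcal R_{(1-t)G'}V]$ solves
$$
(\partial_t+\Delta_{G'})v_t+\tfrac12\Delta^\times_{G'}(v_t,v_t)=0
$$
up to terms of order greater than $M$. On a ball of radius $CR_*$, these terms are $O(L^3g^{M/5})=O(g^{10})$. By Itô's formula, $e^{v_t(\iota\psi+\zeta_t)}$, stopped when $\|\zeta_t\|$ reaches $R'$, is a martingale up to a factor $1+O(g^{10})$.

Under the associated Girsanov measure, the drift of $\zeta_t$ is $\prec\lambda R_*^3$, which tends to zero. The stopping probability is therefore negligible. This proves (3.6) with the event $\sup_t\|\zeta_t\|\le R'$, and likewise with $2R'$.

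The bridge $\zeta_t-t\zeta_1$ is independent of $\zeta_1$, and it is at most $R'$ outside negligible probability. So the left side of (3.6) lies between the two expectations just computed, up to a negligible relative error. This proves the claim.

Now weight the law of $(\psi,\zeta)$ by $e^{[V](\phi)}$. Let $\Omega=\{\|\phi\|\le R\}$ and $\Omega'=\{\|\psi\|,\|\zeta\|\le R_*\}$. By assumption 3, only a negligible fraction of $\Omega$ lies outside $\Omega'$. By (3.6) and assumption 2, both $\psi$ and $\zeta$ are slow on all but a fraction $O(g^{10})$ of $\Omega'$. That part of $\Omega'$ lies in $\Omega$ if $R_0$ is large enough.

Finally, $\hat\zeta_0$ has variance $\prec(\ell/L)^3\le\lambda^3$. Since the constant mode of $\psi$ has Lebesgue measure, $\hat\zeta_0$ is independent of $\phi$, and the weight does not change its law. ∎

**Proposition 3.7.** *For every sufficiently large slow $R$, the unnormalised measure of each model agrees with $e^{[V_{\ell_*}]}\mathbf 1_{\|\psi\|\le R}\,d\nu_{\ell_*}$, up to a constant factor independent of $t$. Here the cutoff is in rescaled units.*

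*Proof.* We pass first to $\ell=M$, and then to $\ell_*$ in $O(\log(1/g))$ steps with ratios in $[2,4]$. Each step is an application of Lemma 3.6.

For a step between two scales, and for the first step of a lattice model, $\psi$ given $\phi$ is Gaussian with bounded variance. Its mean is $\mathsf K\phi$, where $\mathsf K$ is the ratio of the two covariances. This is a smooth, compactly supported multiplier, so assumption 3 holds. Lemma 3.1 supplies the initial cutoff on the lattice.

For the gas, let $u$ have covariance $G$ and Lebesgue measure on its constant mode. The law of $\phi=\Pi u$ is given by a Schur complement of $1-P$. As $(1-\Pi)P$ is negligible, its density on $\{\|\phi\|\le R\}$ is proportional to $e^{-\langle\phi,(1-P)\phi\rangle}$, up to a negligible relative error. So Proposition 2.6 has the required form, with $G'=\Pi(G-G_M)\Pi$.

Assumption 1 follows from (3.1) and the fact that $\Pi\psi-\psi$ is negligible. Given $\phi$, the field $u-\phi$ is Gaussian, with covariance operator at most $2$ and negligible mean. Thus $\mathsf Ku$ is slow, which gives assumption 3. ∎

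## 4. Reduction to a ferromagnet

We work in rescaled units at $\ell_*$, where $\lambda=g^{1/4}$, and write $\prec$ for $\prec_1$.

### 4.1. General framework

By the definition of $G_\ell$, we have $1/\hat G_\ell=k^2/\chi+(\mathcal E-k^2)$. The last term gives a polynomial $\prec\ell_*^{-2}\le g$, which we move into $V^{(1)}$. All models then have the same reference covariance $\chi/k^2$.

Choose a lattice in the torus with spacing $b_*$ comparable to $1/\log(1/g)$. Let $J$ be convolution with the probability distribution on this lattice proportional to the periodisation of $e^{-|x|^2/4}$. By Poisson summation, its symbol differs negligibly from $\tilde J=e^{-k^2}\chi(b_*k)$. The symbol
$$
\hat G'=\frac1{1-\tilde J}-\frac\chi{k^2}
$$
is smooth and nonnegative, and $G'$ satisfies (2.2). The ratio $\chi(1-\tilde J)/k^2$ is smooth and compactly supported.

By the sampling formula with a Schwartz kernel, $V$ is a regular series in the lattice values of $\psi$. Apply Lemma 3.6 to the regular series $\mathcal R_{-G'}V$, and put $\mathcal V=[\mathcal R_{-G'}V]$. Up to a shift of $\hat\phi_0$ by $O_\prec(\lambda^{3/2})$ and a constant factor, the model agrees with
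$$
e^{-\langle\phi,(1-J)\phi\rangle+\mathcal V(\phi)}\,\mathbf 1_{\|\phi\|\le R}\;d\phi. \tag{4.1}
$$
This holds for every slow $R\ge R_0$, and the measure is concentrated on $\{\|\phi\|\le R_0\}$. We fix $R=R_0+1$, and define the cone $\mathcal K$ using functions that are nondecreasing on $[0,R]$.

Let $\mathcal M=\sum_x|\phi_x|^2$. We have $\mathcal V\prec\lambda$. We represent $\int|\psi|^2$ by $b_*^3\mathcal M$, and choose the other kernels as in Proposition 3.4. Two models with $|\delta|\le1$ then satisfy
$$
\mathcal V'-\mathcal V-\delta\lambda^2b_*^3\,\mathcal M\prec g+|\delta|\lambda^3. \tag{4.2}
$$

### 4.2. The change of variables

We consider polynomial vector fields $X=(X_x)$ with real coefficients, in which every monomial has one more factor $\phi$ than $\bar\phi$. Their size is measured by (2.1), with $x$ counted as a variable. Under $\phi\mapsto\phi+X$, the Gaussian weight and the Jacobian change the exponent in (4.1), to first order, by $-\mathcal NX$, where
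$$
\mathcal NX=2\operatorname{Re}\Big(\langle X,(1-J)\phi\rangle-\sum_x\frac{\partial X_x}{\partial\phi_x}\Big).
$$
Below, $\eta$ is bounded from below by a fixed power of $g$.

**Lemma 4.1.** *Let $F\prec\eta$. There are a vector field $X\prec\eta$, a polynomial $K\in\mathcal K$ with $K\prec\eta$, and a number $0\le\kappa\prec\eta$ such that*
$$
F=\mathcal NX+K-\kappa\mathcal M,
$$
*up to a constant and a negligible polynomial.*

*Proof.* We use induction on the degree, so we may take $F$ homogeneous of degree $m$. Outside a negligible part, its kernel is supported on sets of diameter at most some slow $r\ge1$. Let $T=\lceil r^2\log^2(1/g)\rceil$ and $q=J^T$.

Replace the factors $\phi$ by $q\phi$ one at a time, and use $1-q=\sum_{j<T}J^j(1-J)$. This shows that
$$
F(\phi)-F(q\phi)=2\operatorname{Re}\langle X,(1-J)\phi\rangle,\qquad X\prec\eta.
$$
The right side is $\mathcal NX$ plus a polynomial $\prec\eta$ of lower degree. The same applies, with $\eta=1$, to $F_0=\sum_x|\phi_x|^{2m}$.

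Up to a negligible error, the kernel of $q$ is proportional to $e^{-|x|^2/(4T)}$. For $|x-x'|\le r$, it follows that
$$
q(y-x')\le Cq(y-x)+\text{a negligible term}.
$$
Indeed, the ratio is bounded for $|y-x|\le2\sqrt T\log(1/g)$, and the left side is negligible elsewhere.

Hence, for some $0\le\alpha\prec\eta$, the kernel of $F(q\phi)+\alpha F_0(q\phi)$ is nonnegative up to a negligible error. A polynomial with a nonnegative symmetric kernel belongs to $\mathcal K$.

We have thus reduced $F$ to $-\alpha F_0$, modulo terms of the required form and terms of lower degree. Finally, $mR^{2m-2}\mathcal M-F_0$ belongs to $\mathcal K$, because $mR^{2m-2}y^2-y^{2m}$ is nonnegative and nondecreasing on $[0,R]$. ∎

**Lemma 4.2.** *Let $\mathcal V\prec\lambda$ and $F\prec\eta\le\lambda$. There is a polynomial map $\Phi$, with $\Phi-\mathrm{id}\prec\eta$, which pulls back $e^{-\langle\phi,(1-J)\phi\rangle+\mathcal V+F}\,d\phi$ to a constant multiple of*
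$$
e^{-\langle\phi,(1-J)\phi\rangle+\mathcal V+K-\kappa\mathcal M+O(g^{10})}\,d\phi\qquad\text{on }\{\|\phi\|\le R\}.
$$
*Here $K\in\mathcal K$, $K\prec\eta$ and $0\le\kappa\prec\eta$. The map $\Phi$ is injective on this ball, and its image lies between the balls of radii $R-1$ and $R+1$.*

*Proof.* Take $X$ from Lemma 4.1 and substitute $\phi+X$. Expand the logarithm of the real Jacobian as $\sum_n(-1)^{n+1}\operatorname{Tr}(DX)^n/n$. We stop at a fixed order for which the remainder is $O(g^{10})$.

The new interaction is $\mathcal V+F-\mathcal NX+F_1$, where $F_1\prec\eta\lambda$. By the choice of $X$, it equals $\mathcal V+K-\kappa\mathcal M+F_1$. We repeat the argument with $F_1$ in place of $F$. After $M$ steps the remainder is $\prec\eta\lambda^M$, and its value on the ball is $O(g^{10})$.

The composed map differs from the identity by a polynomial vector field $\prec\eta$. On $\{\|\phi\|\le2R\}$, this field has supremum and Lipschitz constant tending to zero. The last claim follows from the contraction principle. ∎

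### 4.3. Comparison of two models

In the original units, we associate to a model $\mathfrak A$ the quantities
$$
\sigma^{\mathfrak A}(t)=\frac1g\,\mathbb E|\hat\phi_0|^2,\qquad \mathfrak p^{\mathfrak A}(t)=\frac1{(gL)^3}\log\frac{Z(t)}{Z(0)}-\frac{t\varrho}g.
$$
For a lattice model, these are $\sigma_n$ and $\mathfrak p_n$. For the gas, $\sigma^{\mathfrak A}=(\rho_0+L^{-3})/g$, and $\mathfrak p^{\mathfrak A}$ is convex with derivative $(\rho-\rho_L)/g$.

**Proposition 4.3.** *Let $\mathfrak A,\mathfrak A'$ be models with the same $g$ and $L$. If $g$ is small and $|t|\le\log(1/g)-1$, then*
$$
\sqrt{\sigma^{\mathfrak A}(t)}\le\sqrt{\sigma^{\mathfrak A'}(t+g^{1/4})}+g^{1/9},\qquad \big|\mathfrak p^{\mathfrak A}(t)-\mathfrak p^{\mathfrak A'}(t)\big|\le g^{2/9}.
$$

*Proof.* Take $t'=t+g^{1/4}$. By (3.5), $\eta=\delta\lambda^2b_*^3$ is comparable to $g^{3/4}b_*^3$. By (4.2), $\mathcal V'-\mathcal V-\eta\mathcal M\prec g$.

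Apply Lemma 4.2 with zero background and $F=\mathcal V$. It turns the first interaction into $K_1-\kappa_1\mathcal M$. The same map turns the second interaction into
$$
K_1-\kappa_1\mathcal M+\eta\mathcal M+F',\qquad F'\prec g+\eta\lambda\prec g.
$$
A second application of Lemma 4.2, now to $F'$, turns this into
$$
K_1-\kappa_1\mathcal M+\big(K_2+(\eta-\kappa_2)\mathcal M\big),\qquad \kappa_2\prec g.
$$
Since $\kappa_2\le\eta$, the bracket belongs to $\mathcal K$. So do $\langle\phi,J\phi\rangle$, $K_1$ and $|\hat\phi_0|^2$. The remaining factors form a rotation-invariant product measure. By Ginibre's inequality, switching on the bracket can only increase $\mathbb E|\hat\phi_0|^2$.

The changes of variables affect the cutoff only outside $\{\|\phi\|\le R_0\}$, at a cost $O(g^{10})$. They move $\hat\phi_0$ by $O_\prec(\lambda)$. In rescaled units, $\sigma^{\mathfrak A}=\lambda^{-1}\mathbb E|\hat\phi_0|^2$, so the error in its square root is $\prec\lambda^{1/2}=g^{1/8}$. This proves the first inequality.

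For the second, take $t'=t$, so that $\delta\lambda^2\prec g$. Remove from $[V_{\ell_*}]$ the constant term of $[W_{\ell_*}]$, and use the common reference measure of Section 4.1. By Proposition 3.4, the remaining interactions of the two models differ by $O_\prec(g(L/\ell_*)^3)$ on the ball.

Proposition 3.7 and (3.3), applied at $t$ and at $0$, now give
$$
\big|\mathfrak p^{\mathfrak A}(t)-\mathfrak p^{\mathfrak A'}(t)\big|\prec(g+\lambda^4)\lambda^{-3}=2g^{1/4}.\qquad ∎
$$

## 5. Proofs of the main results

### 5.1. Proof of Proposition 1.1

Fix $\mathcal L$, and let $n\le n'\le2n$ be even. The two measures (1.3) are lattice models with $g=\mathcal L/n$, $L=n$, and spacings $1$ and $n/n'$.

Apply Proposition 4.3 along successive doublings and sum the geometric errors. Suppose that $g$ is small, $n\le g^{-A}$ and $|t|\le\log(1/g)-2$. Then, for every even $n'\ge n$,
$$
\sqrt{\sigma_n(t)}\le\sqrt{\sigma_{n'}(t+7g^{1/4})}+Cg^{1/9},\qquad |\mathfrak p_n(t)-\mathfrak p_{n'}(t)|\le Cg^{2/9}, \tag{5.1}
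$$
and the same holds with $n$ and $n'$ interchanged. Hence $\mathfrak p_n$ converges to a convex function $\mathfrak p(\cdot,\mathcal L)$, and $\sigma_n$ converges at the continuity points of $\sigma$. The derivatives $r_n$ converge wherever $\mathfrak p(\cdot,\mathcal L)$ is differentiable. This proves part 1.

Now let $\mathcal L$ be large and $\mathcal L'\in[\mathcal L,2\mathcal L]$. Let $n$ be the even integer nearest to $\mathcal L^{5/4}$, put $g=\mathcal L/n$, and let $n'$ be the even integer nearest to $\mathcal L'/g$.

Written on the unit lattice, the models $(n,\mathcal L)$ and $(n',\mathcal L')$ have coefficients that differ by $O_\prec(1/n)$. By Lemma 3.1, we may restrict their spins to a slow radius. Removing the bonds on the faces of a box then shows that each pressure per site is within $O_\prec(1/n)$ of a common infinite-volume value. Therefore
$$
|\mathfrak p_n(t,\mathcal L)-\mathfrak p_{n'}(t,\mathcal L')|\prec g^{-3}/n\prec g^2.
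$$
Combining this with (5.1) for $A=6$, and summing over dyadic $\mathcal L$, proves part 2. It also gives
$$
|\mathfrak p(t)-\mathfrak p_n(t,\mathcal L)|\le Cg^{2/9}\qquad\text{for }|t|\le\tfrac12\log(1/g)+1. \tag{5.2}
$$

Let $S$ be the action (1.3). Integration by parts in $y=\hat\phi_0$ gives $\mathbb E\,\partial_y\partial_{\bar y}S=\mathbb E|\partial_yS|^2\ge0$, that is,
$$
2r_n\ge t-\frac1{8\pi^2}\log\frac1g.
$$
Take $t=\frac12\log(1/g)$ with $g$ small. By (5.2), $\mathfrak p(t+1)-\mathfrak p(t)>0$. On the other hand, convexity and $r_n\le\sigma_n$ give
$$
\mathfrak p(t'')-\mathfrak p(t')\le(t''-t')\,\sigma_-(t'')\qquad(t'<t'').
$$
This shows that $\sigma_-(t+1)>0$, and that $\mathfrak p$ is nonincreasing below $t_c$. ∎

### 5.2. Proof of Theorem 1.3

We may assume that $v$ is fixed and $g$ is small. Compare the gas with the lattice model with $n=2\lceil L/2\rceil$, using Proposition 4.3 in both directions. Then let $n'\to\infty$ in (5.1), applied with the parameter $gL/n\in[g/2,g]$. Together with (2.7), this gives (1.4). It also gives
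$$
|\mathfrak p^{\mathrm{gas}}(t)-\mathfrak p(t,gL)|\le Cg^{2/9}\qquad(|t|\le t_0+1).
$$
Both functions are convex. Taking difference quotients with step $\delta/2$, and using $g^{2/9}=o(\delta^2)$, we obtain (1.5). ∎

### 5.3. Proof of Theorem 1.4

As $a\to0$, the side $gL=8\pi a^{1-\gamma}$ tends to infinity and takes every sufficiently large value. By (1.4) and monotonicity in $t$, we have, for every $\varepsilon>0$,
$$
\sigma_-(t-\varepsilon)\le\liminf_{a\to0}\frac{\rho_0}g\le\sigma_-(t+\varepsilon).
$$
The same holds for the upper limit and $\sigma_+$. This proves part 1.

Part 2 follows from (1.5), the convergence of the convex functions $\mathfrak p(\cdot,\mathcal L)$, and the bound $(\rho_L-\rho_*)/g\prec a^{\gamma-1}$. ∎

## Appendix A. Proof of an auxiliary result for the lattice counterterm

**Lemma A.1.** *Two lattice models with the same $g$ and $L$ satisfy (3.5).*

*Proof.* Formula (2.3) gives
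$$
\mathfrak m=\mu_2+2g^2S_L(b,\ell_*),\qquad S_L(b,\ell)=b^3\sum_x\big(G(x)^3-G_\ell(x)^3\big).
$$
We must show that $S_L(b,\ell_*)+(16\pi^2)^{-1}\log b$ is independent of $b$ up to $O_\prec(g^{1/2})$.

We have $\ell\partial_\ell S_L=3\int\dot G_\ell G_\ell^2$. In Fourier variables, this is a bounded sum of nonnegative terms. Replacing $\mathcal E$ by $k^2$ changes each term by a factor $1+O(\ell^{-2})$. When comparing two spacings, we may therefore replace $\ell_*$ by $\ell=g^{-1/3}$, at a cost $O(g^{2/3})$.

The kernel $G-G_\ell$ is the periodisation of its infinite-volume counterpart, and it decays rapidly beyond distance $\ell$. Its $L^1$ norm is $O(\ell^2)$ and its squared $L^2$ norm is $O(\ell)$. For $|x|\prec\ell$, comparing a Riemann sum with its integral shows that $G_\ell(x)$ differs from its infinite-volume value by $O_\prec(1/L)$. Since $|G_\ell|\le C/\ell$, we obtain
$$
S_L(b,\ell)=S_\infty(b,\ell)+O_\prec(\ell/L).
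$$

Finally, $S_\infty(b,\ell)=S_\infty(1,\ell/b)$ by scaling. Let $c$ be the kernel of $\chi/k^2$ on $\mathbb R^3$, so that $c(x)\sim1/(4\pi|x|)$ at infinity. Then
$$
\ell\partial_\ell S_\infty(1,\ell)=\int\operatorname{div}\big(x\,c(x)^3\big)\,dx+O(\ell^{-2})=\frac1{16\pi^2}+O(\ell^{-2}).
$$
Integrating from $\ell$ to $\ell/b$ proves the claim. ∎
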